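# A short proof that all regular points of a Ricci limit space have the same dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ren recently proved that all regular points of a Ricci limit space have the same dimension. We give a short proof, valid on every RCD(K,N) space, by showing that the dimension has the mean value property for the heat kernel. The proof uses standard heat kernel estimates and the Bakry–Émery inequality. It does not assume the almost-everywhere constancy of dimension, and so reproves that theorem as well.

## 1. Introduction

A point $x$ of a metric space is *$j$-regular*, written $x\in\mathcal R_j$, if every tangent cone at $x$ is isometric to $\mathbb R^j$. In that case put $\dim(x)=j$. Let $\mathcal R=\bigcup_{j\ge1}\mathcal R_j$.

**Theorem 1.** *Let $(X,d,m)$ be an $\mathrm{RCD}(K,N)$ space with $1<N<\infty$ and $\operatorname{supp}m=X$, and suppose that $X$ is not a point. There is a unique integer $k\in[1,N]$ such that $\varnothing\ne\mathcal R=\mathcal R_k$.*

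*In particular, this holds with $k\in\{1,\dots,n\}$ for every nontrivial pointed Gromov–Hausdorff limit of complete connected Riemannian $n$-manifolds with $\mathrm{Ric}\ge-(n-1)g$.*

The second statement follows from the first because, for $n\ge2$, such a limit with a renormalized limit measure is $\mathrm{RCD}(-(n-1),n)$ [CC97, GMS15]. For $n=1$ the limit is a line or a circle.

### Previous results

Cheeger and Colding [CC97] proved that almost every point of a Ricci limit space is regular, and raised the question of whether all regular points have the same dimension. Colding and Naber [CN12] proved that a single $\mathcal R_k$ has full measure. Kapovitch and Li [KL18] proved that $\mathcal R_j=\varnothing$ for $j>k$. The RCD versions of these three results are due to Mondino–Naber [MN19], Bruè–Semola [BS20] and Kitabeppu [Ki19]. Chen [Ch16] settled the case $\mathcal R_1\neq\varnothing$ for Ricci limits.

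Ren [Ren26] excluded all $j<k$, which proves Theorem 1 for Ricci limits. To my knowledge this is the only previous proof. It builds on [CN12, KL18, Ch16, BS20] and has three main parts:

- local square integrability of the logarithm of the $k$-dimensional density of $m$;
- an exact identity relating that logarithm to $\operatorname{tr}\operatorname{Hess}-\Delta$, obtained from Green kernels on $X\times\mathbb R^3$;
- almost monotonicity of a corrected $W$-entropy, combined with a sharp Hessian lower bound.

### What is new

The contribution of this paper is a proof that needs none of these three parts. It uses no Hessians, densities, rectifiability or Lagrangian flows. Of the results on regular sets just listed, it uses only that almost every point is regular. The cases $j<k$ and $j>k$ are treated together. The proof also shows that the tangent cones need only be $\delta(N)$-close to $\mathbb R^j$ (Corollary 5).

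Let $p_t$ be the heat kernel and put $v_s(x)=\log p_{2s}(x,x)$. At each regular point, $v_s(x)\sim\frac12\dim(x)\log(1/s)$ as $s\to0$. Fix a regular point $z$. We show that
$$t\,\frac{d}{dt}\int v_s(x)\,p_t(z,x)\,dm(x)\longrightarrow0\qquad\text{as }t\to0,\ \text{uniformly in }s\le t .$$
Integrating from $t=s$ to $t=1$ and dividing by $\frac12\log(1/s)$ gives
$$\dim(z)=\int\dim(x)\,p_1(z,x)\,dm(x)\qquad\text{for every }z\in\mathcal R. \tag{1}$$
The maximum principle then shows that $\dim$ is constant.

Two ideas are taken from Ren: averaging a logarithmic volume against the heat kernel at $z$, and bounding its derivative along gradient fields. The second appears in [Ren26, Proposition 4.4], which rests on [BS20]. Our version, Lemma 2, is a commutator estimate in the spirit of Ambrosio–Trevisan [AT14], obtained here from the Cauchy–Schwarz inequality. The almost linear functions of Section 4 are parabolic versions, as in [CN12], of the splitting functions of [CC96]. We construct them by the usual semigroup interpolation [BGL14].

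## 2. Standard facts

After rescaling, all spaces are $\mathrm{RCD}(-\kappa,N)$ with $0\le\kappa\le1$. They are proper and geodesic. The letter $C$ denotes constants that depend only on $N$, and integrals are taken with respect to $m$.

Let $P_t=e^{t\Delta}$. Its kernel $p_t(x,y)=p_t^x(y)$ is continuous, symmetric and smooth in $t$, and $\int p_t^x=1$. We use the Leibniz and chain rules for $\nabla$ and $\Delta$, together with the following facts.

**(A) Bishop–Gromov** [St06]. For $0<r\le R$,
$$m(B_R(x))\le C(R/r)^Ne^{CR}\,m(B_r(x)).$$

**(B) Gaussian bounds** [JLZ16, Da97], collected in [AHPT21, §2.2]. Put
$$G_t(x,y)=m(B_{\sqrt t}(x))^{-1}e^{-d(x,y)^2/(5t)}.$$
For $0<t\le4$ and $d(x,x')\le\sqrt t$,
$$
\begin{aligned}
p_t(x,y)&\ge C^{-1}m(B_{\sqrt t}(x))^{-1}e^{-d(x,y)^2/(3t)},\\
p_t(x,y)+\sqrt t\,|\nabla p_t^x|(y)+t\,|\partial_tp_t(x,y)|&\le C\,G_t(x,y),\\
|p_t(x,y)-p_t(x',y)|&\le C\,t^{-1/2}d(x,x')\,G_t(x,y).
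\end{aligned}
$$
The sources allow any constant larger than $4$ in place of $5$. By (A), this slack lets us move the centre of the ball. The last line is the Lipschitz form of the gradient bound.

By (A), $\int e^{d(x,\cdot)/\sqrt t}\,G_t(x,\cdot)\le C$. This controls the tails of the heat kernel integrals below.

**(C) Bakry–Émery inequality** [AGS15, Corollary 2.3]. For $f,g\in W^{1,2}$ put
$$Q_s(f,g)=e^{2\kappa s}P_s\langle\nabla f,\nabla g\rangle-\langle\nabla P_sf,\nabla P_sg\rangle .$$
Then $Q_s(f):=Q_s(f,f)\ge0$ almost everywhere.

**(D) Cutoffs** [MN19, Lemma 3.1]. For every $y$ there is a Lipschitz function $\chi:X\to[0,1]$, equal to $1$ on $B_1(y)$ and supported in $B_2(y)$, with $|\nabla\chi|+|\Delta\chi|\le C$.

**(E) Convergence to Euclidean space.** Let $(X_i,d_i,m_i,z_i)$ be pointed $\mathrm{RCD}(-\kappa_i,N)$ spaces with $\kappa_i\to0$, converging to $(\mathbb R^j,0)$ in the pointed Gromov–Hausdorff sense. Normalize $m_i(B_1(z_i))$ to be the volume of the Euclidean unit ball.

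Then $j\le N$, and $m_i$ converges to Lebesgue measure. Indeed, every subsequential measured limit is $\mathrm{RCD}(0,N)$ [GMS15], and its measure is translation invariant by the splitting theorem [Gi14].

Moreover, by [AHT18, Theorem 3.3],
$$p_{t_i}(x_i,y_i)\to\gamma_t(x-y):=(4\pi t)^{-j/2}e^{-|x-y|^2/(4t)}$$
whenever $x_i\to x$, $y_i\to y$ and $t_i\to t>0$. For $t\in[1,3]$ the first time derivatives converge too, since $\partial_t^2p_t(x,y)=\int\Delta p_{t/2}^x\,\Delta p_{t/2}^y$ is locally uniformly bounded by (B).

**(F) Almost every point is regular** [CC97, MN19]: $m(X\setminus\mathcal R)=0$.

## 3. Differentiating the on-diagonal heat kernel

Fix $s\in(0,1]$ and put
$$q(x)=p_{2s}(x,x)=\|p_s^x\|_2^2,\qquad v_s=\log q .$$
By (A) and (B),
$$\bigl|v_s(x)+\log m(B_{\sqrt s}(x))\bigr|\le C,\qquad \|p_s^x\|_\infty+\sqrt s\,\|\nabla p_s^x\|_\infty\le Cq(x), \tag{2}$$
and
$$\|p_s^x-p_s^y\|_2\le Cs^{-1/2}q(x)^{1/2}d(x,y)\qquad\text{if }d(x,y)\le\sqrt s. \tag{3}$$
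The left side of (3) is at least $|q(x)^{1/2}-q(y)^{1/2}|$, and $X$ is geodesic. Hence
$$\operatorname{Lip}(v_s)\le Cs^{-1/2}. \tag{4}$$

We study the first-order operator
$$T_sf=\langle\nabla v_s,\nabla f\rangle .$$
Although (4) degenerates as $s\to0$, this operator satisfies bounds that are uniform in $s$.

**Lemma 2.** *For every $f\in D(\Delta)$, almost everywhere,*
$$|T_sP_sf|^2\le C\,P_s\bigl((\Delta f)^2\bigr)+Cs^{-1}Q_s(f).$$

*Proof.* Let $Y\subset X$ be countable and dense. By (C), the form $Q_s$ satisfies the Cauchy–Schwarz inequality almost everywhere. By (2), $Q_s(p_s^y)\le Cq(y)^2/s$. So for almost every $x$ and all $y\in Y$,
$$\Bigl|e^{2\kappa s}\!\int p_s^x\,\langle\nabla f,\nabla p_s^y\rangle-\langle\nabla P_sf,\nabla p_{2s}^y\rangle(x)\Bigr|\le Cq(y)\bigl(s^{-1}Q_s(f)(x)\bigr)^{1/2}. \tag{5}$$
We let $y\to x$ within $Y$.

By (3) at time $s/2$, the map $y\mapsto p_s^y=P_{s/2}\,p_{s/2}^y$ is continuous into $W^{1,2}$. So the integral in (5) tends to
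$$\int p_s^x\,\langle\nabla f,\nabla p_s^x\rangle=-\frac12\int(p_s^x)^2\Delta f .$$
By (2), this has absolute value at most $Cq(x)\,P_s|\Delta f|(x)$.

For the second term in (5), use the identity
$$q(x)-2p_{2s}^y(x)+q(y)=\|p_s^x-p_s^y\|_2^2 .$$
By (3), for $d(x,y)<\sqrt s$ the right side has pointwise Lipschitz constant at most $Cs^{-1}q(x)d(x,y)$ as a function of $x$. This bounds $|\nabla(q-2p_{2s}^y)|(x)$ almost everywhere. Hence, for almost every $x$,
$$\langle\nabla P_sf,\nabla p_{2s}^y\rangle(x)\longrightarrow\tfrac12\langle\nabla P_sf,\nabla q\rangle(x)=\tfrac12\,q(x)\,T_sP_sf(x).$$
Divide the limit of (5) by $q(x)$, square, and apply Jensen's inequality. ∎

**Lemma 3.** *If $f$ is locally Lipschitz and $\Delta f\in L^2_{\mathrm{loc}}$, then for every $y\in X$,*
$$\int_{B_1(y)}\bigl(|\nabla f|^2+|T_sf|^2\bigr)\le C\int_{B_2(y)}\bigl(f^2+(\Delta f)^2\bigr). \tag{6}$$
*For every $z\in X$ and $R\ge0$,*
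$$\int_{\{d(z,\cdot)\ge R\}}|T_sp_1^z|\le Ce^{-R}. \tag{7}$$

*Proof.* For $g\in D(\Delta)$, the spectral theorem gives
$$\int Q_s(g)=e^{2\kappa s}\|\nabla g\|_2^2-\|\nabla P_sg\|_2^2\le Cs\bigl(\|g\|_2^2+\|\Delta g\|_2^2\bigr)$$
and $\|\nabla(g-P_sg)\|_2^2\le s\|\Delta g\|_2^2$. Estimate $T_sP_sg$ by Lemma 2 and $T_s(g-P_sg)$ by (4). This yields
$$\|T_sg\|_2^2\le C\bigl(\|g\|_2^2+\|\Delta g\|_2^2\bigr).$$

Take $g=\chi^2f$, with $\chi$ as in (D). Testing $\Delta f$ against $\chi^2f$ bounds $\int\chi^2|\nabla f|^2$ by the right side of (6). Since
$$\Delta g=\chi^2\Delta f+4\chi\langle\nabla\chi,\nabla f\rangle+f\,\Delta(\chi^2),$$
the same bound holds for $\|g\|_2^2+\|\Delta g\|_2^2$. As $g=f$ on $B_1(y)$, this proves (6).

By Cauchy–Schwarz, (6), (B) and (A),
$$\int_{B_1(y)}|T_sp_1^z|\le C\,m(B_2(y))\sup_{B_2(y)}G_1(z,\cdot)\le\frac{C}{m(B_1(z))}\int_{B_{1/2}(y)}e^{-d(z,\cdot)^2/6}.$$
Sum over $y$ in a maximal $1$-separated subset of $\{d(z,\cdot)\ge R\}$. The balls $B_{1/2}(y)$ are disjoint and lie in $\{d(z,\cdot)\ge R-1\}$, so (A) gives (7). ∎

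## 4. Almost Euclidean spaces

**Proposition 4.** *Let $(X_i,d_i,m_i,z_i)$ converge to $\mathbb R^j$ as in (E), and let $s_i\in(0,1]$ be arbitrary. Then*
$$\int_{X_i}|T_{s_i}p_1^{z_i}|\,dm_i\longrightarrow0 .$$

We first show that $T_s$ almost annihilates suitable approximate coordinates. The heat kernel is almost a function of these coordinates, so the chain rule finishes the proof.

*Proof.* We drop the index $i$; all limits are as $i\to\infty$. Realize the convergence inside one metric space. We say that $f\to g$ *locally uniformly* if $f_i(x_i)\to g(x)$ whenever $x_i\to x$. We write $f\approx g$ if $\int_{B_R(z)}|f-g|^2\to0$ for every $R$.

**Step 1.** *For each unit vector $\xi\in\mathbb R^j$ there are uniformly Lipschitz functions $u=u_\xi\in D(\Delta)$ such that $u\to\xi\cdot x$ locally uniformly and*
$$\Delta u\approx0,\qquad|\nabla u|^2\approx1,\qquad T_su\approx0 .$$

Extend $x\mapsto\xi\cdot x$ to a $1$-Lipschitz function on the ambient space, restrict it to $X_i$, and truncate it between $\pm(i-d(z_i,\cdot))^+$. This gives compactly supported $1$-Lipschitz functions $b$ with $b\to\xi\cdot x$ locally uniformly.

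By (B) and (E), the heat kernel integrals of $b$ and $b^2$ converge to their Euclidean values. Thus, locally uniformly in space and uniformly in $\tau\in[1,3]$,
$$P_\tau b\to\xi\cdot x,\qquad\Delta P_\tau b\to0. \tag{8}$$
Likewise $P_4(b^2)(z)\to8$ and $P_4b(z)\to0$. Also $|\Delta P_\tau b|\le C$ everywhere for $\tau\in[1,3]$, because
$$\Delta P_\tau b(x)=\int\partial_\tau p_\tau^x\,\bigl(b-b(x)\bigr).$$

For $0\le\tau<4$ put
$$E(\tau)=e^{-2\kappa\tau}\int|\nabla P_\tau b|^2\,p_{4-\tau}^z .$$
By the semigroup law and (C), for $0<h<4-\tau$,
$$E(\tau)-E(\tau+h)=e^{-2\kappa(\tau+h)}\int Q_h(P_\tau b)\,p_{4-\tau-h}^z\ge0. \tag{9}$$
So $E$ is nonincreasing and $0\le E\le E(0)\le1$.

The derivative of $\tau\mapsto\int(P_\tau b)^2p_{4-\tau}^z$ is $-2e^{2\kappa\tau}E(\tau)$. Therefore
$$2\int_0^4e^{2\kappa\tau}E(\tau)\,d\tau=P_4(b^2)(z)-(P_4b(z))^2\longrightarrow8 .$$
Since $\kappa\to0$ and $\int_0^4E\,d\tau\le3+E(3)$, it follows that $\eta:=1-E(3)\to0$.

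Next,
$$\int_1^2\bigl(E(\tau)-E(\tau+s)\bigr)\,d\tau=\int_1^{1+s}E\,d\tau-\int_2^{2+s}E\,d\tau\le s\eta .$$
So we may choose $\tau\in[1,2]$ with $E(\tau)-E(\tau+s)\le s\eta$. Put
$$u=P_{\tau+s}b,\qquad\rho=p^z_{4-\tau-s}.$$
Apply Lemma 2 to $f=P_\tau b$ and integrate against $\rho$. By (9),
$$\int|T_su|^2\rho\le C\int(\Delta P_\tau b)^2\,p_{4-\tau}^z+C\eta .$$
The right side tends to zero by (8) and the bound $|\Delta P_\tau b|\le C$.

By (C) we have $|\nabla u|^2\le e^{6\kappa}$, and
$$\int\bigl(e^{6\kappa}-|\nabla u|^2\bigr)\rho\le e^{6\kappa}-E(3)\longrightarrow0 .$$
Finally, $4-\tau-s\in[1,3]$. By (B), $\rho$ therefore has a positive lower bound on each $B_R(z)$ that is independent of $i$. Hence $T_su\approx0$ and $|\nabla u|^2\approx1$. Together with (8), this proves Step 1.

**Step 2.** *We have $T_sp_1^z\approx0$.*

Let $e_1,\dots,e_j$ be the standard basis, and put $u_\alpha=u_{e_\alpha}$ and $U=(u_1,\dots,u_j)$. For $\alpha\ne\beta$ let $\xi=(e_\alpha+e_\beta)/\sqrt2$. The function $w=u_\alpha+u_\beta-\sqrt2\,u_\xi$ satisfies $w\approx0$ and $\Delta w\approx0$, so $|\nabla w|\approx0$ by (6). Here and below we cover $B_R(z)$ by a bounded number of unit balls.

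All these gradients are uniformly bounded, so $|\nabla u_\alpha+\nabla u_\beta|^2\approx2$. Hence
$$\langle\nabla u_\alpha,\nabla u_\beta\rangle\approx\delta_{\alpha\beta}\qquad\text{for all }\alpha,\beta .$$

Write $\gamma=\gamma_1$ for the Euclidean Gaussian. Since $U$ converges locally uniformly to the identity, (E) gives $\gamma(U)\approx p_1^z$. By the chain rule and the convergence of time derivatives in (E),
$$\Delta\bigl(\gamma(U)\bigr)=\sum_{\alpha,\beta}\partial_{\alpha\beta}\gamma(U)\langle\nabla u_\alpha,\nabla u_\beta\rangle+\sum_\alpha\partial_\alpha\gamma(U)\,\Delta u_\alpha\approx(\Delta\gamma)(U)\approx\Delta p_1^z .$$
Applying (6) to $p_1^z-\gamma(U)$ now gives
$$T_sp_1^z\approx T_s\bigl(\gamma(U)\bigr)=\sum_\alpha\partial_\alpha\gamma(U)\,T_su_\alpha\approx0 .$$

Step 2 and (7) show that $\limsup\int|T_sp_1^z|\le Ce^{-R}$ for every $R$. This proves the proposition. ∎

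## 5. Proof of Theorem 1

For $0<s\le\frac12$ put
$$D_s=\frac{2v_s}{\log(1/s)} .$$
If $x\in\mathcal R_j$, then (E) gives $m(B_r(x))/m(B_{r/2}(x))\to2^j$ as $r\to0$. Summing logarithms over dyadic scales gives $\log m(B_r(x))/\log r\to j$. By (2),
$$\lim_{s\to0}D_s(x)=\dim(x)\qquad\text{for every }x\in\mathcal R. \tag{10}$$

Fix any $z\in X$. By (2) and (A), $|D_s(x)|\le C_z(1+d(z,x))$, with a constant $C_z$ independent of $s$ and $x$. So (F), (10) and dominated convergence give
$$\lim_{s\to0}\int D_s\,p_1^z=\int\dim(x)\,p_1(z,x)\,dm(x). \tag{11}$$

For $0<t\le1$ put
$$\varepsilon(t)=\sup_{0<s\le t}\ t\int|T_sp_t^z| .$$
For any $c>0$, the rescaled space $(X,d/\sqrt t,cm)$ is $\mathrm{RCD}(-\kappa t,N)$, and its heat kernel at time $\sigma$ is $c^{-1}p_{t\sigma}$. Thus $t\int|T_sp_t^z|$ is exactly the quantity $\int|T_{s/t}\,p_1^z|$ computed in the rescaled space. By (7) with $R=0$, we have $\varepsilon(t)\le C$. By Proposition 4,
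$$\lim_{t\to0}\varepsilon(t)=0\qquad\text{if }z\in\mathcal R. \tag{12}$$

By (4) and (B),
$$\Bigl|\int v_s\,p_s^z-v_s(z)\Bigr|\le Cs^{-1/2}\int d(z,\cdot)\,p_s^z\le C .$$
Since $v_s$ is Lipschitz, the Gaussian bounds also justify
$$\frac d{dt}\int v_s\,p_t^z=\int v_s\,\Delta p_t^z=-\int T_sp_t^z .$$
For $s\le t\le1$ this derivative has absolute value at most $\varepsilon(t)/t$. Integrating over $[s,1]$ gives, whenever $s<t_0\le1$,
$$\Bigl|\int v_s\,p_1^z-v_s(z)\Bigr|\le C+C\log(1/t_0)+\log(1/s)\sup_{t\le t_0}\varepsilon(t).$$
Divide by $\frac12\log(1/s)$, let $s\to0$, and then let $t_0\to0$. We obtain
$$\limsup_{s\to0}\Bigl|\int D_s\,p_1^z-D_s(z)\Bigr|\le2\limsup_{t\to0}\varepsilon(t). \tag{13}$$
For $z\in\mathcal R$, statements (10)–(13) give the mean value property (1).

By (F), $\mathcal R$ is nonempty. By (E), $\dim$ takes integer values in $[1,N]$. Let $k$ be its largest value, and apply (1) at a point of $\mathcal R_k$. The heat kernel is positive and has integral one, so $\dim=k$ almost everywhere. Applying (1) at an arbitrary regular point $z$ now gives $\dim(z)=k$.

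Thus $\varnothing\ne\mathcal R=\mathcal R_k$. The integer $k$ is unique because the sets $\mathcal R_j$ are disjoint. ∎

Since dimensions are integers, the argument tolerates a fixed error. Fix a metric inducing pointed Gromov–Hausdorff convergence.

**Corollary 5.** *There is $\delta=\delta(N)>0$ with the following property. Let $X$ and $k$ be as in Theorem 1, and let $1\le j\le N$ be an integer. If every tangent cone at some point $z\in X$ is within distance $\delta$ of $(\mathbb R^j,0)$, then $j=k$.*

*Proof.* Arguing by contradiction with (E) and Proposition 4, we find $\delta>0$ such that every pointed $\mathrm{RCD}(-\delta,N)$ space within distance $2\delta$ of $(\mathbb R^j,0)$ satisfies, at its base point $z$,
$$\sup_{0<s\le1}\int|T_sp_1^z|\le\frac18,\qquad\Bigl|\log_2\frac{m(B_1(z))}{m(B_{1/2}(z))}-j\Bigr|\le\frac14 .$$
By compactness, this applies to $(X,d/r,m,z)$ for all small $r$.

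The first bound gives $\limsup_{t\to0}\varepsilon(t)\le\frac18$. With (11) and (13), this yields $\limsup_{s\to0}|D_s(z)-k|\le\frac14$. The second bound gives $\limsup_{s\to0}|D_s(z)-j|\le\frac14$, as in the proof of (10). Hence $|j-k|\le\frac12$, and so $j=k$. ∎
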